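\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Seg}{\operatorname{Seg}}
\newcommand{\rk}{\operatorname{rk}}

\title{Stanley's conjecture for matroids with many disjoint bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A pure $O$-sequence counts, degree by degree, the divisors of a finite set of monomials which all have the same degree. Stanley conjectured in 1977 that the $h$-vector of the independence complex of a matroid is such a sequence. We prove the conjecture for every matroid which has $40$ pairwise disjoint bases, with no restriction on its rank, corank or representability. Three disjoint bases suffice if the matroid has rank $r$ and at least $10^{6r}$ bases. In particular, the conjecture holds for the cycle matroid of every $80$-edge-connected graph.
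\end{abstract}

\maketitle

\section{Introduction}

Let $(h_0,h_1,\dots,h_r)$ be the $h$-vector of the independence complex of a rank $r$ matroid without coloops. Stanley \cite{St} showed that there is an order ideal of monomials with exactly $h_i$ members of degree $i$. He conjectured that the order ideal can be chosen to be pure, so that all of its maximal members have degree $r$. Much of the later work on the possible $h$-vectors of matroids has been guided by this conjecture.

Several of its numerical consequences are now theorems. For $i\le r/2$ a pure $O$-sequence satisfies $h_{i-1}\le h_i\le h_{r-i}$ \cite{Hi}, and in the same range the differences $g_i=h_i-h_{i-1}$ satisfy Macaulay's inequalities \cite{Ha}. Chari \cite{Ch} proved the first statement for matroids. Swartz \cite{Sw} proved the second by constructing $g$-elements, as did Hausel and Sturmfels \cite{HS} for matroids representable over the rationals. We also know that the $h$-vector is log-concave \cite{ADH}, \cite{BST}. The conjecture itself has been verified for special families. These include cographic \cite{Me}, cotransversal \cite{Oh1} and paving matroids \cite{MNRV}, truncations and matroids with $h_r\le5$ \cite{CKV}, matroids of corank two \cite{DKK}, and matroids of rank at most four \cite{HSZ}, \cite{KS}. The graphic case is open. It is known for cones \cite{Ko} and for some other graphs with a small dominating set. See \cite{Oh2} for a recent account.

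We show that a bounded amount of packing is all that the conjecture needs. By Theorem \ref{main}, the $h$-vector of a rank $r$ matroid $M$ is a pure $O$-sequence in each of the following two cases.
\begin{enumerate}
\item[(A)] $M$ has $40$ pairwise disjoint bases.
\item[(B)] $M$ has three pairwise disjoint bases, and at least $10^{6r}$ bases in all.
\end{enumerate}
The number $40$ does not depend on the rank, and every matroid is a restriction of one which satisfies (A). Examples include all $80$-edge-connected graphs, and all matroids with a transitive automorphism group and at least $40r$ elements. We do not settle the conjecture for all matroids. What follows in general is that a counterexample must have a contraction with fewer than $40$ elements per unit of rank (Corollary \ref{packing}).

If the entire sequence $(g_0,\dots,g_r)$ is an $O$-sequence, then it is known that the $h$-vector is pure \cite{BMMNZ}. However, under (A) the $h$-vector can decrease through a positive fraction of its entries and end exponentially far below its maximum. A direct sum of many parallel classes of size $40$ does this. So we cut the $h$-vector in two. While it is growing quickly we realize it with compressed order ideals, using the Chow ring of the dual matroid to control the $g_i$ (Section \ref{chow}). The remaining entries are realized by the divisors of a random set of monomials of degree $r$. The disjoint bases give inequalities (Section \ref{bases}) which allow us to choose the probabilities so that every expected count has a prescribed value. The fluctuations are then corrected exactly (Section \ref{construction}).

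Our reference for matroids is \cite{O}. Throughout, $M$ is a matroid of rank $r$ on a set $E$ of $n$ elements, $d=n-r$ is its corank, and $M-e$ is the deletion of $e$. The base of the natural logarithm is written $\ee$.

\section{Complexes}

The \emph{independence complex} $\Delta(M)$ consists of the independent subsets of $E$. Its \emph{$h$-vector} is defined by
$$h_M(t)=\sum_{I\in\Delta(M)}(t-1)^{r-|I|}=h_0t^r+h_1t^{r-1}+\dots+h_r.$$
Thus $h_0=1$, and $h_M(1)$ is the number of bases. We write $h_i(M)$ when the matroid needs to be specified, and we set $h_i=0$ for $i<0$ and $i>r$. For all $i$ put $g_i=h_i-h_{i-1}$. Deleting a loop or a coloop does not change any $h_i$. If $M$ has no loops, then $h_1=d$.

\begin{prop}\label{identities}
Let $M$ have no loops or coloops, and let $e\in E$. Then for all $i$,
\begin{enumerate}
\item $h_i(M)=h_i(M-e)+h_{i-1}(M/e)$.
\item $\sum_{f\in E}h_i(M/f)=(i+1)h_{i+1}(M)+(r-i)h_i(M)$.
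\item $h_i(M)-h_i(M/e)=\sum_{C}h_{i+1-|C|}(M/C)$, where $C$ runs over the circuits which contain $e$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first formula, sort the independent sets according to whether they contain $e$. For the second,
$$\sum_f h_{M/f}(t)=\sum_I|I|(t-1)^{r-|I|}=r\,h_M(t)-(t-1)h_M'(t).$$
For the third, the pairs $J$, $J\cup e$ with $J\in\Delta(M/e)$ contribute $t\,h_{M/e}(t)$ to $h_M(t)$. Any other independent set $I$ misses $e$, and $I\cup e$ contains a unique circuit $C$, which contains $e$. The sets $I$ which give a fixed $C$ are the sets $(C-e)\cup J$ with $J\in\Delta(M/C)$. As $M/C$ has rank $r-|C|+1$, they contribute $h_{M/C}(t)$.
\end{proof}

\begin{thm}\label{logconcave} \cite{ADH}, \cite{BST}
The $h$-vector of a matroid is nonnegative, has no internal zeros, and satisfies $h_i^2\ge h_{i-1}h_{i+1}$ for all $i$.
\end{thm}

In particular, if $g_j>0$, then $g_0,\dots,g_j$ are all positive.

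\section{Order ideals}

\begin{defn}
An \emph{order ideal} is a finite nonempty set of monomials which is closed under taking divisors. It is \emph{pure} if all of its maximal members have the same degree. A \emph{(pure) $O$-sequence} is a sequence which counts the members of a (pure) order ideal by degree.
\end{defn}

Order the monomials of degree $i$ in $z_0,z_1,z_2,\dots$ as follows. Find the largest index at which the exponents of two monomials differ. The monomial with the smaller exponent there comes first. Let $\Seg_i(b)$ be the set of the first $b$ monomials of degree $i$. For $s\ge1$ the monomials of degree $i$ in the first $s$ variables form such a segment. Their number is
$$W(s,i)=\binom{s+i-1}{i}.$$
The \emph{shadow} of a set of monomials of degree $i\ge1$ is the set of their divisors of degree $i-1$. Let $\partial_i(b)$ be the size of the shadow of $\Seg_i(b)$.

\begin{thm}\label{macaulay} \cite{Ma}
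The shadow of $\Seg_i(b)$ is $\Seg_{i-1}(\partial_i(b))$, and the shadow of any set of $b$ monomials of degree $i$ has at least $\partial_i(b)$ members.
\end{thm}

So nonnegative integers $b_0=1,b_1,\dots,b_j$ form an $O$-sequence if and only if $\partial_i(b_i)\le b_{i-1}$ for $1\le i\le j$, and then the union of the sets $\Seg_i(b_i)$ is an order ideal. These are Macaulay's inequalities, usually written $b_{i+1}\le b_i^{<i>}$. It is immediate from the definition of the order that
\begin{equation}\label{stable}
\text{if } w\in\Seg_i(b) \text{ and } z_k \text{ divides } w, \text{ then } z_0w/z_k\in\Seg_i(b).
\end{equation}
Hence the multiples of $z_0$ in $\Seg_i(b)$ are exactly the products of $z_0$ with the members of its shadow. In particular, $\partial_i(b)\le b$. We also need a standard inequality, compare \cite{BFS}.

\begin{prop}\label{subadditive}
If $i\ge1$ and $A,B\ge0$, then
$$\partial_{i+1}(A+B)\le\max\{\partial_{i+1}(A)+\partial_i(B),\,B\}.$$
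\end{prop}

\begin{proof}
Take the first $A$ monomials of degree $i+1$ in $z_1,z_2,\dots$, together with $z_0\Seg_i(B)$. The shadow of this set contains $\partial_i(B)$ multiples of $z_0$. The rest of the shadow is the union of two initial segments in $z_1,z_2,\dots$, whose sizes are $\partial_{i+1}(A)$ and $B-\partial_i(B)$. Now apply Theorem \ref{macaulay}.
\end{proof}

The next proposition turns an approximate realization of the last entries of a sequence into an exact realization of the whole sequence.

\begin{prop}\label{completion}
Let $h_0=1,h_1,\dots,h_r$ be integers, let $g_0=1$ and $g_i=h_i-h_{i-1}$, and suppose that $(g_0,\dots,g_j)$ is an $O$-sequence for some $j\le r$. Let $T$ be a finite set of monomials of degree $r$ in $z_1,z_2,\dots$, all of whose divisors of degree $j$ lie in $\Seg_j(g_j)$. Put $R_0=0$, and for $1\le i\le r-j$ put
$$R_i=h_{j+i}-h_j-\#\{\text{monomials of degree $j+i$ which divide a member of }T\}$$
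and $\varepsilon_i=R_i-R_{i-1}$. If $g_j\ge\varepsilon_1\ge\dots\ge\varepsilon_{r-j}\ge0$, then $(h_0,\dots,h_r)$ is a pure $O$-sequence.
\end{prop}

\begin{proof}
Put $\varepsilon_0=g_j$ and
$$\Gamma=\bigcup_{i=0}^{j}\Seg_i(g_i)\ \cup\ \bigcup_{i=1}^{r-j}z_0^i\,\Seg_j(\varepsilon_i).$$
Let $i\ge1$ and $w\in\Seg_j(\varepsilon_i)$. If $z_0^iw$ is divided by one of its variables, the result is $z_0^{i-1}w$ or $z_0^{i-1}(z_0w/z_k)$. By (\ref{stable}) it lies in $z_0^{i-1}\Seg_j(\varepsilon_{i-1})$. So $\Gamma$ is an order ideal.

Let $x$ be a new variable, and let $\Gamma'$ be the set of monomials $wx^b$ of degree at most $r$ with $w\in\Gamma$. Then $\Gamma'$ is a pure order ideal. It has $h_i$ members of degree $i$ for $i\le j$, and $h_j+R_i$ members of degree $j+i$. The divisors of members of $T$ which have degree at most $j$ lie in $\Gamma$. Those of larger degree do not lie in $\Gamma'$, because every member of $\Gamma'$ of degree larger than $j$ is divisible by $x$ or $z_0$. Adding all the divisors of members of $T$ to $\Gamma'$ therefore gives the required pure order ideal.
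\end{proof}

When $j=r$ and $T$ is empty, this is the criterion from \cite{BMMNZ} mentioned in the introduction. It is the criterion used for truncations in \cite{CKV}.

\section{The ring $A(M^*)$}\label{chow}

In order to use Proposition \ref{completion} we need Macaulay's inequalities for the $g_i$ past the middle of the $h$-vector, where $g$-elements give no information.

Let $N$ be a loopless matroid of rank $d\ge2$ on $E$. Its Chow ring $A(N)$ is the graded $\R$-algebra with a generator $x_F$ of degree one for each nonempty proper flat $F$. The relations say that $x_Fx_G=0$ when $F$ and $G$ are incomparable, and that $\alpha=\sum_{F\ni e}x_F$ does not depend on $e\in E$. There is a linear map $\deg:A^{d-1}(N)\to\R$ which takes the value $1$ on the product of each maximal chain. The \emph{hypersimplex classes} are
$$\gamma_k=(n-k)\alpha-\sum_{|F|>k}(|F|-k)x_F,\qquad 1\le k\le n-1.$$
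They are nef, and
\begin{equation}\label{difference}
\gamma_k-\gamma_{k+1}=\alpha-\sum_{|F|>k}x_F.
\end{equation}

\begin{thm}\label{hodge} \cite{AHK}, \cite{BST}, \cite{KK}
\begin{enumerate}
\item For $0\le m\le n-d$, we have $\deg(\gamma_{m+1}\cdots\gamma_{m+d-1})=(d-1)!\,h_{n-d-m}(N^*)$.
\item For every nonempty proper flat $F$, we have $x_F\gamma_{|F|}=0$. If $d\ge3$ and $k_1,\dots,k_{d-2}<|F|$, then $\deg(x_F\gamma_{k_1}\cdots\gamma_{k_{d-2}})$ is zero unless $F$ is a hyperplane. In that case it is the degree of $\gamma_{k_1}\cdots\gamma_{k_{d-2}}$ in $A(N|F)$.
\item Let $d\ge3$, let $\Omega$ be a product of $d-3$ hypersimplex classes, and let $H$ be nef. Then for every $V\in A^1(N)$,
$$\deg(HV\Omega)^2\ge\deg(H^2\Omega)\deg(V^2\Omega).$$
\end{enumerate}
\end{thm}

The first part is the formula of Berget, Spink and Tseng \cite[Corollary 1.6]{BST}. The second part, and the above expression for $\gamma_k$, can be found in \cite[Section 2]{KK}. The third part is the mixed Hodge--Riemann relation in degree one. It is stated in the introduction of \cite{BST} for nef $V$. The general case follows by applying that statement to $H$ and $H+\epsilon V$ with $H$ ample, and then letting $H$ approach the boundary of the nef cone.

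\begin{prop}\label{monotone}
Let $M$ have no loops or coloops, and let $d\ge3$ and $j\ge1$. If $g_{j+1}(M)\ge g_j(M)>0$, then $g_j(M/e)\le g_j(M)$ for every $e\in E$.
\end{prop}

\begin{proof}
We work in $A(M^*)$. Put $m=r-j$, which is positive since $g_{j+1}>0$. Define
$$\Omega=\gamma_{m+2}\cdots\gamma_{m+d-2},\qquad H=\gamma_{m+d-1},\qquad H'=\gamma_{m+1},$$
$$L=\alpha-\sum_{|F|\ge m+d-1}x_F,\qquad D=\sum_{\substack{|F|\ge m+d-1\\ e\notin F}}x_F,$$
where $\Omega=1$ if $d=3$. For two classes of degree one write $\langle U,V\rangle=\deg(UV\Omega)/(d-2)!$.

By (\ref{difference}) and $x_F\gamma_{|F|}=0$, the class $\gamma_k-\gamma_{k+1}-L$ is annihilated by $\Omega$ for $m+1\le k\le m+d-2$. It is annihilated by $H\Omega$ for $k=m+d-1$ as well, and by $H'\Omega$ for $k=m$ as well. Summing over $k$ gives
\begin{align*}
(H'-H)\Omega&=(d-2)L\Omega,\\
(\gamma_{m+1}-\gamma_{m+d})H\Omega&=(d-1)LH\Omega,\\
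(\gamma_m-\gamma_{m+d-1})H'\Omega&=(d-1)LH'\Omega.
\end{align*}
Theorem \ref{hodge}(1) now shows that $\langle L,H\rangle=g_j$ and $\langle L,H'\rangle=g_{j+1}$. Therefore
$$\langle L,L\rangle=\frac{g_{j+1}-g_j}{d-2}\ge0,\qquad
\langle H,H\rangle=\langle\gamma_{m+d}+L,H\rangle=(d-1)h_{j-1}+g_j>0.$$

Put $c_i=h_i(M)-h_i(M/e)$. By Proposition \ref{identities}(3), $c_i\ge0$. The hyperplanes of $M^*$ which miss $e$ are the sets $F=E-C$, where $C$ is a circuit of $M$ containing $e$. The dual of $M^*|F$ is $M/C$, and $|F|\ge m+d-1$ exactly when $|C|\le j+1$. So the first two parts of Theorem \ref{hodge} give
$$\langle D,H\rangle=\sum_{C\ni e}h_{j-|C|}(M/C)=c_{j-1},\qquad
\langle D,H'\rangle=\sum_{C\ni e}h_{j+1-|C|}(M/C)=c_j.$$
Hence $\langle D,L\rangle=(c_j-c_{j-1})/(d-2)$.

The class $D+L$ is the sum of the $x_G$ with $e\in G$ and $|G|<m+d-1$. Every such $G$ is incomparable with every flat which appears in $D$. So $D^2=-DL$. Now let $\theta=c_{j-1}/g_j\ge0$ and $V=D-\theta L$. Then $\langle V,H\rangle=0$, and by Theorem \ref{hodge}(3),
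$$0\ge\langle V,V\rangle=-(1+2\theta)\langle D,L\rangle+\theta^2\langle L,L\rangle.$$
It follows that $\langle D,L\rangle\ge0$. Thus $g_j(M)-g_j(M/e)=c_j-c_{j-1}\ge0$.
\end{proof}

\begin{cor}\label{gsequence}
If $g_j(M)>0$, then $(g_0(M),\dots,g_j(M))$ is an $O$-sequence.
\end{cor}

\begin{proof}
Write $b^+=\max\{b,0\}$. We show by induction on $n$ that $\partial_{i+1}(g_{i+1}^+)\le g_i^+$ for all $i\ge0$. This is clear for $i=0$, and it is clear when $g_{i+1}\le0$. So let $i\ge1$ and $g_{i+1}>0$. Then $i<r$, and $g_{i-1}$ and $g_i$ are positive. Since $\partial_{i+1}(b)\le b$, we may assume that $g_{i+1}>g_i$. We may also assume that $M$ has no loops or coloops. An $O$-sequence with $h_1\le2$ never increases by more than one at a time. As the $h$-vector is an $O$-sequence \cite{St} and $g_{i+1}\ge2$, we have $d\ge3$.

By Proposition \ref{identities}(2),
$$\sum_{e\in E}g_{i-1}(M/e)=i\,g_i+(r-i+2)g_{i-1}>0.$$
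Choose $e$ with $g_{i-1}(M/e)>0$. Put $A=g_{i+1}(M-e)$ and $B=g_i(M/e)^+$. Proposition \ref{identities}(1) gives $g_{i+1}\le A+B$, and Proposition \ref{monotone} gives $B\le g_i$. So $A>0$, and hence $g_i(M-e)>0$. By Proposition \ref{subadditive} and the induction hypothesis,
$$\partial_{i+1}(g_{i+1})\le\max\{g_i(M-e)+g_{i-1}(M/e),\,B\}=g_i.\qedhere$$
\end{proof}

The idea of applying the Hodge--Riemann relation to a product of consecutive hypersimplex classes is due to Berget, Spink and Tseng, who used it to prove a strong form of Theorem \ref{logconcave}. The class $D$ is added here in order to follow a single element.

\section{Disjoint bases}\label{bases}

From now on it is convenient to read the $h$-vector backwards. Put $p_m=h_{r-m}$, so that $h_M(t)=\sum_mp_mt^m$.

\begin{thm}\label{shift}
If $M$ has $a+1$ pairwise disjoint bases, then
$$h_M(t)=\sum_{k=0}^r\eta_k(t+a)^k,\qquad\text{with } \eta_r=1 \text{ and all } \eta_k\ge0.$$
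\end{thm}

\begin{proof}
The base polytope of $M$ is the convex hull of the indicator vectors of the bases. Let $P(M)$ be the set of $u\in\R^E$ which are coordinatewise at least as large as some point of the base polytope. Define
$$\Phi_M(u,y)=\sum_{I\in\Delta(M)}(y-1)^{r-|I|}\prod_{e\in I}u_e.$$
We claim that if $u\in P(M)$, then the coefficients of $\Phi_M$ as a polynomial in $y$ are nonnegative. The proof is by induction on $r$, the case $r=0$ being trivial.

If $J$ is independent, then differentiating $\Phi_M$ once in each $u_e$ with $e\in J$ gives $\Phi_{M/J}$. If $J$ is dependent, it gives zero. Every basis of $M$ contains a basis of $M/J$, so deleting the coordinates in $J$ maps $P(M)$ into $P(M/J)$. Fix a power of $y$ and let $\phi(u)$ be its coefficient. By the induction hypothesis, $\partial\phi/\partial u_e\ge0$ and $\partial^2\phi/\partial u_e\partial u_f\ge0$ on $P(M)$. Also, $\phi$ is affine in each variable. So $\phi$ attains its minimum over $P(M)$ on the base polytope, and $\phi$ is concave in every direction $1_e-1_f$.

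Among the minimizers in the base polytope choose a point $u$ of largest Euclidean norm. Suppose that $u$ is not a vertex. Then it lies in the relative interior of a face which contains an edge, and every edge of the base polytope is parallel to some $1_e-1_f$ \cite{GGMS}. So the two points $u\pm\epsilon(1_e-1_f)$ lie in the polytope for small $\epsilon>0$. By concavity both are minimizers, and one of them has larger norm than $u$. Therefore $u$ is a vertex. At a vertex $\Phi_M=y^r$, and the claim follows.

The average of $a+1$ disjoint bases shows that $P(M)$ contains the vector $u$ whose coordinates all equal $1/(a+1)$. For this vector,
$$h_M(t)=(a+1)^r\,\Phi_M\Bigl(u,\frac{t+a}{a+1}\Bigr).\qedhere$$
\end{proof}

The argument in the third paragraph is pipage rounding \cite{AS}, \cite{CCPV}.

\begin{cor}\label{ratios}
Suppose that $M$ has $a+1\ge2$ pairwise disjoint bases. Then,
\begin{enumerate}
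\item $p_0\ge a^r$ and $p_0\ge\bigl(\frac{a}{a+1}\bigr)^rh_M(1)$.
\item The numbers $\mu_m=m+a(m+1)p_{m+1}/p_m$ satisfy $\mu_0\le\mu_1\le\dots\le\mu_r=r$.
\item $a(m+1)p_{m+1}\le(r-m)p_m$ for $0\le m\le r$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $p_m=\sum_k\eta_k\binom{k}{m}a^{k-m}$ and $h_M(1)=\sum_k\eta_k(a+1)^k$. This gives (1). It also shows that $\mu_m$ is the mean of $k$ with respect to the weights $\eta_k\binom{k}{m}a^k$. Up to a constant factor, the weights for $m+1$ are obtained from those for $m$ by multiplying by $k-m$. Multiplying by an increasing function cannot lower the mean. This gives (2), and (3) is the inequality $\mu_m\le r$.
\end{proof}

The two cases of the main theorem have the same proof, with the following constants.
$$\begin{array}{c|ccccc}
 & a & K & \nu & \lambda & \beta\\ \hline
\text{(A)} & 39 & 5 & 14 & 3 & 1.06\\
\text{(B)} & 2 & 100 & 10^5 & 0.2 & 5.6
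\end{array}$$
In either case $M$ has $a+1$ pairwise disjoint bases. Let $\ell$ be the least $m\ge0$ such that $p_{m+1}<p_m/K$. Put
$$j=r-\ell,\qquad \delta=2^r\sqrt{p_0}.$$
The $h$-vector will be cut at degree $j$.

\begin{prop}\label{shape}
Let $M$ satisfy \textup{(A)} or \textup{(B)}, and let $r\ge1$. Then,
\begin{enumerate}
\item $h_i\ge(\ee\nu)^i$ for $0\le i\le r$. Furthermore, $j\ge1$ and $g_j>\frac45p_\ell$.
\item $p_m\le Kp_{m+1}$ for $0\le m<\ell$, and $a\ell\le K(j+1)$.
\item If $\ell=1$, then $p_1\le0.52\,p_0$. If $\ell\ge2$, then $p_\ell\le p_m/3$ for $0\le m<\ell$.
\item $2\ell(\ell+1)\delta\le p_m/100$ for $0\le m\le\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Corollary \ref{ratios}(1), $p_0\ge39^r$ in case (A) and $p_0\ge800^{2r}$ in case (B). In both cases $h_r\ge(\ee\nu)^r$, and log-concavity gives $h_i\ge h_r^{i/r}$. In particular $h_1>Kh_0$, so $\ell\le r-1$. Finally, $g_j=p_\ell-p_{\ell+1}>(1-1/K)p_\ell$.

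(2) The first statement is the minimality of $\ell$. If $\ell\ge1$, combine it with Corollary \ref{ratios}(3) for $m=\ell-1$ to obtain the second.

(3) Put $b=a(\ell+1)/K$. For $m<\ell$ we have $\mu_m\le\mu_\ell<\ell+b$, so
$$\frac{p_{m+1}}{p_m}\le\frac{\ell-m+b}{a(m+1)}.$$
Multiply these inequalities and bound the product of the numerators by the $\ell^{th}$ power of their mean. The result is
$$\frac{p_\ell}{p_0}\le\kappa^\ell\,\frac{(\ell+1)^\ell}{\ell!},\qquad\text{where }\kappa=\frac1{2a}+\frac1K\le0.26.$$
The right-hand side is at most $0.52$ when $\ell=1$, and less than $0.31$ when $\ell=2$. It decreases with $\ell$ because $\ee\kappa<1$. When $\ell\ge2$ we also have
$$\frac{p_\ell}{p_{\ell-1}}\le\frac1{a\ell}+\frac{\ell+1}{K\ell}\le\frac1{2a}+\frac3{2K}<\frac13.$$
By log-concavity, $p_m\ge\min\{p_0,p_{\ell-1}\}$ for $0\le m<\ell$. This proves (3).

(4) Assume that $\ell\ge1$. Since $p_m\ge K^{-\ell}p_0$, it is enough to show that
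$$2^{-r}K^{-\ell}\sqrt{p_0}\ge200\,\ell(\ell+1).$$
In case (A), part (2) gives $r\ge8.8\ell-1\ge7.8\ell$. So the left-hand side is at least $3^{7.8\ell}5^{-\ell}>1000^\ell$. In case (B) it is at least $400^r100^{-\ell}\ge400\cdot4^\ell$. Each of these bounds suffices.
\end{proof}

\section{An order ideal for $\Delta(M)$}\label{construction}

\begin{thm}\label{main}
Let $M$ be a matroid of rank $r$. Suppose that either
\begin{enumerate}
\item[(A)] $M$ has $40$ pairwise disjoint bases, or
\item[(B)] $M$ has three pairwise disjoint bases, and at least $10^{6r}$ bases in all.
\end{enumerate}
Then the $h$-vector of $\Delta(M)$ is a pure $O$-sequence.
\end{thm}

\begin{proof}
We may assume that $r\ge1$, and we keep the notation of the last section. By Proposition \ref{shape}(1) and Corollary \ref{gsequence}, $(g_0,\dots,g_j)$ is an $O$-sequence. If $\ell=0$, then Proposition \ref{completion} with $T$ empty finishes the proof. So assume that $\ell\ge1$. We will construct a set $T$ to which Proposition \ref{completion} applies. Put
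$$\tau=\frac{\beta K}{\nu-1},\qquad\sigma=\frac{a+K}{a(\nu-1)}.$$
In both cases $K\le\nu$, $\sigma<1$, and
\begin{equation}\label{constants}
\beta(1-\ee^{-\lambda})\ge1,\qquad\tau<0.41,\qquad
\tau+\frac{\beta\lambda}{a}\cdot\frac{1+\sigma}{1-\sigma}<\frac35.
\end{equation}
Indeed, the two terms of the last sum are less than $0.408$ and $0.098$ in case (A), and less than $0.006$ and $0.561$ in case (B).

\smallskip
\emph{The variables.} For $0\le k<\ell$ let $n_k$ be the least positive integer such that $W(n_k,r-k)\ge\beta p_k$. Let $Z_k$ be the set of all monomials in $z_1,\dots,z_{n_k}$. Any two of the sets $Z_k$ are nested. For $i\ge1$ we have $W(s,i)\le(\ee(s+i-1)/i)^i$. So Proposition \ref{shape}(1) implies that
\begin{equation}\label{many}
n_k-1\ge(\nu-1)(r-k)\ge(\nu-1)(j+1).
\end{equation}
By Proposition \ref{shape}(2), $r<(j+1)(a+K)/a$. Hence
\begin{equation}\label{sigma}
r/n_k\le\sigma.
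\end{equation}
The minimality of $n_k$ and (\ref{many}) give
$$W(n_k,r-k)=\Bigl(1+\frac{r-k}{n_k-1}\Bigr)W(n_k-1,r-k)\le\frac{\beta\nu}{\nu-1}\,p_k.$$
For $1\le i\le r-k$ they also give $W(n_k,i-1)/W(n_k,i)=i/(n_k+i-1)\le1/\nu$. Since $p_k\le K^{m-k}p_m$, we conclude that
\begin{equation}\label{tail}
W(n_k,r-m)\le\frac{\beta\nu}{\nu-1}\Bigl(\frac K\nu\Bigr)^{m-k}p_m\le\tau p_m
\qquad\text{for }k<m\le\ell.
\end{equation}

Let $s$ be the largest of the $n_k$. By (\ref{many}), (\ref{tail}) and Proposition \ref{shape}(1),
$$W(s+1,j)=\Bigl(1+\frac js\Bigr)W(s,j)\le\frac{14}{13}\,\tau p_\ell<g_j.$$
So $\Seg_j(g_j)$ contains every monomial of degree $j$ in $z_0,\dots,z_s$. Thus any set $T$ of monomials of degree $r$ in $z_1,\dots,z_s$ satisfies the condition on divisors in Proposition \ref{completion}.

\smallskip
\emph{The random set.} Let $y=(y_0,\dots,y_{\ell-1})\in[0,\lambda]^\ell$. Form $T$ by including each monomial $u$ of degree $r$ in $z_1,\dots,z_s$ independently, with probability
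$$1-\exp\Bigl(-\sum_{k:\,u\in Z_k}\frac{y_k}{W(n_k,k)}\Bigr).$$
Call a monomial \emph{covered} if it divides a member of $T$. A monomial $w$ of degree $r-m$ has $W(n_k,m)$ multiples of degree $r$ in $Z_k$ if $w\in Z_k$, and none otherwise. So it is covered with probability
\begin{equation}\label{covered}
1-\exp\Bigl(-\sum_{k:\,w\in Z_k}y_k\frac{W(n_k,m)}{W(n_k,k)}\Bigr).
\end{equation}
For $0\le m<\ell$ let $t_m$ be the number of covered monomials of degree $r-m$, and let $X_m(y)$ be its expectation. Our targets for these expectations are
$$q_m=p_m-p_\ell-\rho_{\ell-m},\qquad\text{where }\rho_i=4\delta\sum_{k=1}^{i}(\ell-k+1).$$
Note that $\rho_i\le2\ell(\ell+1)\delta$. By Proposition \ref{shape}(3) and (4), $0<q_m<p_m$ for all $m<\ell$, and
\begin{equation}\label{target}
q_m>\tfrac35\,p_m\qquad\text{if }\ell\ge2.
\end{equation}

\smallskip
\emph{The probabilities.} We claim that there is a $y$ such that $X_m(y)=q_m$ for all $m<\ell$. Consider the continuous map from $[0,\lambda]^\ell$ to itself which replaces each $y_m$ by the point of $[0,\lambda]$ nearest to $y_m+q_m-X_m(y)$. By Brouwer's theorem it has a fixed point $y$. At this point, $X_m<q_m$ implies $y_m=\lambda$, and $X_m>q_m$ implies $y_m=0$. If $y_m=\lambda$, then (\ref{covered}) and (\ref{constants}) give
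$$X_m\ge(1-\ee^{-\lambda})W(n_m,r-m)\ge p_m>q_m.$$
So $X_m\ge q_m$ for every $m$.

Suppose that equality fails somewhere, and let $m$ be the largest index with $X_m>q_m$. Then $y_m=0$. If $\ell=1$, this makes $T$ empty and $X_0=0<q_0$, a contradiction. So $\ell\ge2$. For $i<\ell$ and $w$ of degree $r-i$ put
$$I_i(w)=\sum_{k\ge i:\,w\in Z_k}y_k\frac{W(n_k,i)}{W(n_k,k)},\qquad
Y_i=\sum_wI_i(w)=\sum_{k\ge i}y_k\frac{W(n_k,r-i)\,W(n_k,i)}{W(n_k,k)}.$$
By (\ref{tail}) and the nesting of the $Z_k$, at most $\tau p_m$ monomials of degree $r-m$ lie in some $Z_k$ with $k<m$. Any other monomial $w$ of this degree is covered with probability $1-\exp(-I_m(w))\le I_m(w)$. Therefore
\begin{equation}\label{split}
X_m\le\tau p_m+Y_m.
\end{equation}

If $m=\ell-1$, then $Y_m=0$. Suppose instead that $m+1<\ell$. By (\ref{sigma}),
$$\frac{W(n_k,r-m)\,W(n_k,m)}{W(n_k,r-m-1)\,W(n_k,m+1)}
=\frac{n_k+r-m-1}{r-m}\cdot\frac{m+1}{n_k+m}\le(1+\sigma)\frac{m+1}{r-m}.$$
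Since $y_m=0$, this shows that
$$Y_m\le(1+\sigma)\frac{m+1}{r-m}\,Y_{m+1}.$$
Next, $W(n_k,i)/W(n_k,i+1)=(i+1)/(n_k+i)\le\sigma$ for $i<r$. Summing a geometric series gives $I_{m+1}(w)\le\lambda/(1-\sigma)$. For $0\le I\le\lambda/(1-\sigma)$, concavity and (\ref{constants}) give
$$1-\ee^{-I}\ge\frac{(1-\sigma)(1-\ee^{-\lambda})}{\lambda}\,I\ge\frac{1-\sigma}{\beta\lambda}\,I.$$
So (\ref{covered}) implies that $Y_{m+1}\le\beta\lambda X_{m+1}/(1-\sigma)$. By the choice of $m$, we have $X_{m+1}=q_{m+1}<p_{m+1}$. Combining these estimates with Corollary \ref{ratios}(3),
$$Y_m\le\beta\lambda\,\frac{1+\sigma}{1-\sigma}\cdot\frac{m+1}{r-m}\,p_{m+1}
\le\frac{\beta\lambda}{a}\cdot\frac{1+\sigma}{1-\sigma}\,p_m.$$
Whether or not $m=\ell-1$, it now follows from (\ref{split}), (\ref{constants}) and (\ref{target}) that $X_m<\frac35p_m<q_m$. This contradiction proves the claim.

\smallskip
\emph{The correction.} Fix $y$ as in the claim. A monomial of degree $r$ has at most $\binom rm$ divisors of degree $r-m$. So adding one monomial to $T$, or removing one, changes $t_m$ by at most $\binom rm$. The inclusion probabilities sum to $X_0=q_0<p_0$. By the Efron--Stein inequality \cite{Ste}, the variance of $t_m$ is at most $p_0\binom rm^2$. Hence the expectation of $\sum_m(t_m-q_m)^2$ is at most $4^rp_0=\delta^2$. Choose an outcome $T$ such that
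$$|t_m-q_m|\le\delta\qquad\text{for all }m<\ell.$$
In the notation of Proposition \ref{completion}, $R_i=p_{\ell-i}-p_\ell-t_{\ell-i}$ for $1\le i\le\ell$. So $|R_i-\rho_i|\le\delta$, and
$$|\varepsilon_i-4\delta(\ell-i+1)|\le2\delta.$$
Consequently $\varepsilon_1\ge\varepsilon_2\ge\dots\ge\varepsilon_\ell>0$. Finally, by Proposition \ref{shape}(4) and (1),
$$\varepsilon_1\le(4\ell+2)\delta\le p_\ell/50<g_j.$$
Proposition \ref{completion} now shows that $(h_0,\dots,h_r)$ is a pure $O$-sequence.
\end{proof}

\begin{cor}\label{packing}
The $h$-vector of $\Delta(M)$ is a pure $O$-sequence in each of the following cases.
\begin{enumerate}
\item $|E-F|\ge40(r-\rk F)$ for every flat $F$.
\item $M$ is the cycle matroid of an $80$-edge-connected graph.
\item The automorphism group of $M$ is transitive on $E$, and $n\ge40r$.
\end{enumerate}
\end{cor}

\begin{proof}
By Edmonds' base packing theorem \cite{Ed}, (1) is equivalent to (A). In (2), a flat $F$ with $k\ge2$ components, counting isolated vertices, misses at least $80k/2$ edges and has rank $r-k+1$. So (1) holds. In (3), a uniformly random basis contains each element with probability $r/n$. It contains at least $r-\rk F$ elements of $E-F$. So $|E-F|\,r/n\ge r-\rk F$, and (1) holds again.
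\end{proof}

The third case includes the matroids of all cyclic codes of rate at most $1/40$, over every finite field. We have not tried to find the best constants in Theorem \ref{main}. The construction does need some room, since a direct sum of two-element circuits has two disjoint bases and its order ideal is generated by a single monomial. We do not know whether Stanley's conjecture holds for every matroid with two disjoint bases. A positive answer would include all $4$-edge-connected graphs.

\end{document}
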